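# Congestion approximators of quality $O(\log n)$ in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li, Rao and Wang construct a congestion approximator of quality $O(\log^{10}(nW))$ in nearly linear time. The best quality known in nearly linear time is $O(\log^2 n\log\log n)$. We achieve $O(\log n)$. More strongly, we compute polylogarithmically many trees that dominate the graph and preserve every cut within $O(\log n)$ on average. The bound for trees is optimal. The bound for congestion approximators is optimal up to a factor $O(\log\log n)$ among all families of nearly linear total size.

## 1. Introduction

Let $G=(V,E)$ be a connected simple undirected graph with $n$ vertices, $m$ edges and capacities $c_e\in[1,W]$. Write $\partial S$ for the set of edges leaving $S\subseteq V$, and $\delta(S)$ for their total capacity. A *demand* is a vector $\chi\in\mathbb R^V$ with $\chi(V)=0$.

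As in [LRW], a *congestion approximator of quality $\alpha$* is a family $\mathcal C$ of vertex sets with the following property: every demand satisfying $|\chi(C)|\le\delta(C)$ for all $C\in\mathcal C$ can be routed with congestion $\alpha$. Its *total size* is $\sum_{C\in\mathcal C}|C|$.

### Previous results

For polynomially bounded capacities, the bounds are as follows.

| Quality | Time | Structure | Source |
|---|---|---|---|
| $O(\log^{10}n)$ | $\tilde O(m)$ | one tree | Li, Rao, Wang [LRW] |
| $O(\log^5 n)$ | $\tilde O(m)$ | one tree | Fleischmann, Li, Li [FLL] |
| $O(\log^4 n)$ | $\tilde O(m)$ | one tree | Räcke, Shah, Täubig [RST]; Peng [P] |
| $O(\log^2 n\log\log n)$ | $\tilde O(m)$ | one tree | Henzinger, Münk, Räcke [HMR]; Agassy, Dorfman, Kaplan [ADK]; Vaughn [V] |
| $O(\log^{1.5}n\log\log n)$ | polynomial | one tree | Räcke, Shah [RS] |
| $O(\log n\log\log n)$ | existence only | one tree | [RS] |
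| $O(\log n)$ | polynomial | $\tilde O(m)$ trees | Räcke [R] |
| $O(\log n)$ | $\tilde O(m)$ | $\log^{O(1)}n$ trees | **this paper** |

### New results

**Theorem 1.** A randomized algorithm computes, with high probability, a congestion approximator of quality $O(\log n)$. It takes time $m\log^{O(1)}n\cdot\log(2W)$, and the output has total size $n\log^{O(1)}n\cdot\log(2W)$.

A *hierarchy* $T$ is a rooted tree with leaf set $V$. We identify each node with the set $C$ of leaves below it, and give the edge to its parent capacity $\delta(C)$. Define
$$\operatorname{cut}_T(S)=\min_x\sum_{C\text{ non-root}}\delta(C)\,|x_C-x_{\operatorname{parent}(C)}|,$$
where $x$ ranges over the $0/1$ labelings of the nodes that equal $1_S$ on the leaves. For any such labeling,
$$1_S=\text{const}+\sum_C\theta_C1_C,\qquad \theta_C=x_C-x_{\operatorname{parent}(C)}\in\{0,\pm1\}.\tag{1}$$
In particular $\delta(S)\le\operatorname{cut}_T(S)$.

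**Theorem 2.** Suppose the capacities are integers bounded by $n^{O(1)}$. In $\tilde O(m)$ time one can compute $N=\log^{O(1)}n$ hierarchies $T_1,\dots,T_N$ of height $O(\log n)$ such that, with high probability, simultaneously for all $S\subseteq V$,
$$\frac1N\sum_{k=1}^N\operatorname{cut}_{T_k}(S)\le O(\log n)\,\delta(S).$$

To my knowledge, even the existence of polylogarithmically many such trees is new.

**Theorem 3.** Consider the $k\times k$ grid with unit capacities, where $4\mid k$ and $n=k^2$.

(a) Every congestion approximator of total size at most $\Lambda n$, with $\Lambda\ge1$, has quality $\Omega(\log n/\log(2\Lambda))$. The family need not be laminar.

(b) For every distribution over hierarchies, some cut has $\mathbb E\operatorname{cut}_T(S)=\Omega(\log n)\,\delta(S)$.

Part (b) is essentially the grid bound of Alon, Karp, Peleg and West [AKPW], and is included for completeness.

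Our family is a union of polylogarithmically many laminar families. We do not improve the bounds for a single tree, and Theorem 2 concerns cuts rather than multicommodity flows. The algorithm uses a polylogarithmic-quality approximator as a black box, so it does not speed up maximum flow.

### Method and credit

We run multiplicative weights over the edges, as in [R]. Given edge weights, we sample a hierarchy from a diffusion. Entropy telescopes across scales, so the weighted average load on the edges is $O(\log n)$.

The obstacle to using few rounds is that individual loads can be polynomially large. We show that very large loads carry little weight, and then use a crude approximator to truncate them. The same crude approximator provides coordinates in which matrix concentration handles all cuts at once.

Several ingredients adapt known ideas.

- Electrical flows and $\ell_1$ sketches were combined with multiplicative weights in [GHRSS], building on the localization theorem of [SRS].
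- Charging a random walk's variation to entropy increments is classical; see [BDKY]. I recall it being applied to electrical-flow localization in [GNS].
- Section 4 combines correlated sampling [KT] with precision sampling [AKO].
- Trimming clusters by a flow follows [RST, SW, LRW].

The only results used without proof are max-flow/min-cut and the five tools in Section 2.

## 2. Notation and tools

Until Section 8, capacities are integers bounded by $n^{O(1)}$. We assume $n$ is sufficiently large and put $\lambda=\log_2n$. The notation $x\lesssim y$ hides a constant depending only on the capacity exponent and the desired failure exponent.

Orient the edges arbitrarily and let $\nabla_e\phi=\phi(a)-\phi(b)$ for $e=ab$. For $F\subseteq E$, let $\deg_F(u)$ be the capacity of the edges of $F$ at $u$, and put
$$\mathrm{TV}_F(\phi)=\sum_{e\in F}c_e|\nabla_e\phi|,\qquad \mathrm{TV}=\mathrm{TV}_E.$$
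We write $a\cdot\phi=\sum_ua(u)\phi(u)$. The vector $a|_U$ agrees with $a$ on $U$ and is zero elsewhere.

**(A) Seed** [LRW, Theorem 5.1 and Claim 5.2; also RST, P]. In $\tilde O(m)$ time one can compute a laminar congestion approximator $\mathcal S$ of quality $\alpha=\lambda^{O(1)}$. It contains all singletons, and each vertex lies in at most $\nu=O(\lambda)$ of its sets. We fix such an $\mathcal S$ and discard $V$ from it.

**(B) Fair cuts** [LNPS, Theorem 1.3]. In an undirected network with polynomial capacity ratio, one can compute a *2-fair* source–sink cut in nearly linear time. This means that some feasible source–sink flow sends at least half of the capacity of every cut edge toward the sink side.

**(C) Linear systems** [ST]. A symmetric diagonally dominant system can be solved to relative error $\epsilon$ in the matrix norm in time nearly linear in its number of nonzeros, times $\log(1/\epsilon)$.

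**(D) $\ell_1$ sketches** [I]. Let $\xi$ have independent standard Cauchy entries. The median of $O(\log n)$ independent copies of $|\xi\cdot x|$ is $(1\pm0.1)\|x\|_1$.

**(E) Matrix Azuma inequality** [T, Theorem 7.1]. If $Y_1,\dots,Y_\ell$ are symmetric $d\times d$ martingale differences of norm at most $R$, then $\sum_jY_j\preceq tI$ with probability at least $1-d\exp(-t^2/(8\ell R^2))$.

Tools (A)–(D) succeed with high probability. We analyze an ideal execution in which any invalid answer is replaced by a valid one, and the comparisons in Section 4 are exact. With high probability it coincides with the real execution.

**Lemma 4.** For each $S\subseteq V$ there is $\theta\in\{0,\pm1\}^{\mathcal S}$ such that
$$1_S=\text{const}+\sum_{C\in\mathcal S}\theta_C1_C,\qquad \sum_{C\in\mathcal S}|\theta_C|\delta(C)\le\alpha\,\delta(S).$$

*Proof.* In the hierarchy defined by $\mathcal S$, take a maximum flow from the leaves in $S$ to the other leaves. Its net outflows at the leaves form a demand $\chi$ with $|\chi(C)|\le\delta(C)$ for all $C\in\mathcal S$. Its value is therefore $\chi(S)\le\alpha\delta(S)$. Apply (1) to a minimum cut of the hierarchy. ∎

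## 3. A diffusion

Throughout Sections 3–6, fix a probability vector $p$ on $E$ with
$$p_e\ge \frac{c_e}{2c(E)}.\tag{2}$$
Put $\mu(u)=\sum_{e\ni u}p_e$ and $w_e=c_e^2/p_e$, so that $\mu(V)=2$. Define
$$\langle\phi,\phi'\rangle=\sum_u\mu(u)\phi(u)\phi'(u),\qquad \mathcal E(\phi,\phi')=\sum_ew_e\nabla_e\phi\,\nabla_e\phi'.$$
Write $\|\phi\|^2=\langle\phi,\phi\rangle$ and $\mathcal E(\phi)=\mathcal E(\phi,\phi)$. Since $c_e=\sqrt{p_ew_e}$, Cauchy–Schwarz gives
$$\mathrm{TV}_Y(\phi)\le\sqrt{p(Y)\,\mathcal E(\phi)}\qquad(Y\subseteq E).\tag{3}$$

Let $\mathcal L$ be the operator with $\langle\mathcal L\phi,\phi'\rangle=\mathcal E(\phi,\phi')$. Set $r_i=2^i/c(E)$ and $t_i=r_i^2$. Let $L=O(\lambda)$ be the least index with $r_L\ge\lambda$. For $1\le i\le L$ define
$$R_i=(I+t_i\mathcal L)^{-1},\qquad P_0=I,\qquad P_i=R_iP_{i-1}.$$
The $R_i$ are commuting stochastic matrices with positive entries, and they are self-adjoint for $\langle\cdot,\cdot\rangle$. All parameters are polynomially bounded. Hence, by (C), we can apply $P_i$ to a polynomially bounded vector in $\tilde O(m)$ time, with any inverse-polynomial additive error.

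The densities $h_{i,u}(z)=P_i(u,z)/\mu(z)$ satisfy
$$h_{i,u}(z)=h_{i,z}(u),\qquad h_{i-1,u}-h_{i,u}=t_i\mathcal Lh_{i,u},\qquad h_{i,u}=\sum_vR_i(u,v)h_{i-1,v}.\tag{4}$$

Define
$$\psi_i(u,e)=\frac{c_e}{p_e}\sum_{j=1}^it_j|\nabla_eh_{j,u}|.$$
This bounds the congestion on $e$ caused by diffusing one unit from $u$. For every $g\in\mathbb R^V$,
$$\sum_zP_i(u,z)|g(z)-g(u)|\le\sum_ec_e\psi_i(u,e)|\nabla_eg|.\tag{5}$$
Indeed, put $\phi=|g-g(u)|$. By (4), the left side equals $\langle h_{i,u}-h_{0,u},\phi\rangle=-\sum_{j=1}^it_j\mathcal E(h_{j,u},\phi)$, and $|\nabla_e\phi|\le|\nabla_eg|$.

### The entropy budget

With the convention $0/0=0$, let
$$I_i(u)=t_i\sum_{e=ab}w_e\frac{(\nabla_eh_{i,u})^2}{h_{i,u}(a)+h_{i,u}(b)}.$$

**Lemma 5.** For every $u$, $\sum_{i=0}^LI_i(u)\lesssim\lambda$.

*Proof.* By (2), $t_0w_e\le4p_e$, so $I_0(u)\le4$. Let $\mathrm{Ent}_i=\sum_z\mu(z)h_{i,u}(z)\ln h_{i,u}(z)$. For $i\ge1$, convexity of $x\ln x$ and (4) give
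$$\mathrm{Ent}_{i-1}-\mathrm{Ent}_i\ge\langle h_{i-1,u}-h_{i,u},\,1+\ln h_{i,u}\rangle=t_i\mathcal E(h_{i,u},\ln h_{i,u})\ge I_i(u).$$
The last step uses $(x-y)(\ln x-\ln y)\ge(x-y)^2/(x+y)$. Finally, $\mathrm{Ent}_0=\ln(1/\mu(u))\lesssim\lambda$, and $\mathrm{Ent}_L\ge-\ln2$ by Jensen's inequality. ∎

Define
$$\kappa_i=\sum_{j=0}^L2^{-|i-j|/4}\Big(1+\sum_u\mu(u)I_j(u)\Big).$$
Then
$$\kappa_i\ge1,\qquad\sum_i\kappa_i\lesssim\lambda,\qquad\kappa_j\le2^{|i-j|/4}\kappa_i.\tag{6}$$

For $e=ab$ let $x_i(e)=\|P_i(a,\cdot)-P_i(b,\cdot)\|_1$, and put $\sigma_i(u)=\sum_{e\ni u}c_ex_i(e)$. By symmetry of the densities and Cauchy–Schwarz,
$$x_i(e)^2\le2\sum_z\mu(z)\frac{(\nabla_eh_{i,z})^2}{h_{i,z}(a)+h_{i,z}(b)}.$$
Thus $t_i\sum_ew_ex_i(e)^2\le2\kappa_i$. Another application of Cauchy–Schwarz gives
$$\sigma_i\cdot\phi=\sum_{e=ab}c_ex_i(e)(\phi(a)+\phi(b))\le\frac{2\sqrt{\kappa_i}}{r_i}\|\phi\|.\tag{7}$$

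### The cost of diffusing a weight

For $Y\subseteq E$ let $\ell_i^Y(u)=\sum_{e\in Y}p_e\psi_i(u,e)$. We also use the norm $\|\phi\|_*=\|\phi\|+\|\phi\|_\infty/\sqrt\lambda$.

**Lemma 6.**

(a) Let $0<\gamma\le1$. Suppose that $a\ge0$ satisfies
$$a\cdot\phi\lesssim\gamma\frac{\sqrt{\kappa_i}}{r_i}\|\phi\|_*+\mathrm{TV}(\phi)\quad\text{for all }\phi\ge0.$$
Then $a\cdot\ell_i^E\lesssim\sqrt\gamma\,\kappa_i$.

(b) For every $Y\subseteq E$ there is a function $\bar\ell\ge\ell_i^Y$ with
$$\|\bar\ell\|\lesssim r_i\sqrt{\lambda p(Y)},\qquad\mathrm{TV}(\bar\ell)\lesssim\lambda^{3/2}\sqrt{p(Y)},\qquad\|\bar\ell\|_\infty\lesssim r_i\sqrt\lambda.$$

*Proof.* Let $d_j^Y(u)=\mathrm{TV}_Y(h_{j,u})$, so that $\ell_i^Y=\sum_{j=1}^it_jd_j^Y$. By Cauchy–Schwarz,
$$t_j\,d_j^Y(u)^2\le I_j(u)\sum_{e=ab\in Y}p_e\big(h_{j,u}(a)+h_{j,u}(b)\big).$$
The last sum is at most $1$, and its $\mu$-weighted sum over $u$ is $2p(Y)$. With Lemma 5, this gives
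$$\|d_j^E\|\le\frac{\sqrt{\kappa_j}}{r_j},\qquad\|d_j^Y\|_\infty\lesssim\frac{\sqrt\lambda}{r_j},\qquad\|d_j^Y\|\lesssim\frac{\sqrt{\lambda p(Y)}}{r_j}.\tag{8}$$

Put $f_j^Y=t_jR_jd_{j-1}^Y$. The last identity in (4) implies $t_jd_j^Y\le f_j^Y$. The operator $R_j$ contracts both $\|\cdot\|$ and $\|\cdot\|_\infty$. The spectral theorem gives $t_j\mathcal E(R_j\phi)\le\|\phi\|^2$, and therefore
$$\mathcal E(f_j^Y)\le t_j\|d_{j-1}^Y\|^2.\tag{9}$$
Part (b) follows from (3), (8) and (9), with $\bar\ell=\sum_{j=1}^if_j^Y$.

For (a), write $f_j=f_j^E$. Then $\|f_j\|_*\lesssim r_j\sqrt{\kappa_j}$ and $\mathcal E(f_j)\lesssim\kappa_j$. Set
$$\tau_j=\sqrt{r_ir_j/\gamma},\qquad \phi=\sum_{j=1}^i\max(f_j,\tau_j)\ \ge\ \ell_i^E.$$
By (6), $\|\phi\|_*\lesssim r_i\sqrt{\kappa_i/\gamma}$.

The function $\max(f_j,\tau_j)$ varies only on edges that meet $\{f_j>\tau_j\}$. These edges have $p$-mass at most $\|f_j\|^2/\tau_j^2$. So (3) and (6) give
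$$\mathrm{TV}(\phi)\lesssim\sum_{j\le i}\frac{r_j\kappa_j}{\tau_j}\le\sqrt\gamma\,\kappa_i\sum_{j\le i}2^{-(i-j)/4}\lesssim\sqrt\gamma\,\kappa_i.$$
Now apply the hypothesis to $\phi$. ∎

## 4. Sampling from all rows of $P_i$ at once

**Lemma 7.** Fix an inverse polynomial $\zeta=n^{-O(1)}$. In $\tilde O(m)$ time one can sample a labeling $z:V\to V$ such that, for all $u,y\in V$ and all edges $e=ab$,
$$\Pr[z(u)=y]\le48P_i(u,y)+\zeta,\qquad\Pr[z(a)\ne z(b)]\le48\,x_i(e).$$

*Proof.* Let $\Theta=\lambda^4$ and $M=4n\Theta$, and let $q=O(\lambda)$ be a large enough integer. A *trial* draws the following independently.

- For each $y\in V$, a number $X_y$ with density $x^{-2}$ on $[1,M]$ and the remaining mass at $0$. Thus $\mathbb EX_y=\ln M\lesssim\lambda$.
- For each $y\in V$, a uniform word $\omega(y)\in\{0,1\}^q$.
- Uniform thresholds $\tau_0\in[\Theta,2\Theta]$ and $\tau_1,\dots,\tau_q\in[\Theta/3,2\Theta/3]$.

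For a probability vector $v$ on $V$, put $Y=\sum_yv_yX_y$ and $Y_j=\sum_yv_yX_y\omega_j(y)$. The *state* of $v$ is "silent" if $Y<\tau_0$. Otherwise it is the word $(1[Y_j\ge\tau_j])_{j\le q}$. The trial *proposes* $y$ if the state equals $\omega(y)$, taking the least such $y$ in a fixed order. We prove three facts about one trial.

*(i) Some vertex is proposed with probability at least $1/(8\Theta)$.* The events
$$\{v_yX_y\ge2\Theta\ \text{ and }\ Y-v_yX_y<\Theta/3\},\qquad y\in V,$$
are disjoint, and each forces the state $\omega(y)$. By independence and Markov's inequality, their total probability is at least
$$\frac12\sum_y\Big(\frac{v_y}{2\Theta}-\frac1M\Big)=\frac1{8\Theta}.$$

*(ii) A given $y$ is proposed with probability at most $6v_y/\Theta+(3/4)^q$.* We have $\Pr[v_yX_y\ge\Theta/6]\le6v_y/\Theta$. Condition on all the $X$'s, with $v_yX_y<\Theta/6$, and on all words except $\omega(y)$. Let $A_j$ be the contribution of the other vertices to $Y_j$. Bit $j$ agrees with $\omega_j(y)$ with probability
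$$\tfrac12+\tfrac12\Pr[A_j<\tau_j\le A_j+v_yX_y]\le\tfrac34,$$
independently for different $j$.

*(iii) The states of $v$ and $v'$ differ with probability at most $3\|v-v'\|_1/\Theta$.* Move along the segment $v^s=(1-s)v+sv'$. If the states differ, then either $Y$ crosses $\tau_0$, or $Y\ge\Theta$ throughout and some $Y_j$ crosses $\tau_j$. Integrating over the thresholds bounds the probability by
$$\frac1\Theta\int_0^1\sum_y|v_y-v'_y|\;\mathbb E\Big[X_y\Big(1[\Theta\le Y\le2\Theta]+3\sum_{j=1}^q1\big[\min(Y_j,Y-Y_j)\ge\tfrac\Theta3\big]\Big)\Big]ds,$$
where $Y$ and $Y_j$ are evaluated at $v^s$.

Fix $s$ and $y$, and let $Y'=Y-v^s_yX_y$, which is independent of $X_y$. If $Y'<\Theta/3$, the sum over $j$ vanishes, and the first indicator confines $v_y^sX_y$ to $[2\Theta/3,2\Theta]$. This case contributes at most $\ln3$ to the expectation. The case $Y'\ge\Theta/3$ has probability at most $3\ln M/\Theta$, so it contributes at most $3(1+3q)(\ln M)^2/\Theta\le1$. This proves (iii).

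Now run $O(\Theta\lambda)$ independent trials. Let $z(u)$ be the first proposal for $P_i(u,\cdot)$, or a fixed default vertex if there is none. By (i), the expected number of trials up to the first proposal is at most $8\Theta$, and the default is used with probability at most $\zeta/2$. Multiplying (ii) by $8\Theta$ gives the first claim.

If $z(a)\ne z(b)$, then the two states differ in the first trial in which either vertex receives a proposal. Multiplying (iii) by $8\Theta$ gives the second claim.

One trial, for all $u$ together, needs $q+1$ applications of $P_i$. Each threshold is uniform on an interval of length at least $1$. So with high probability a small enough inverse-polynomial solver error changes no comparison. ∎

## 5. Building one hierarchy

### Background weights

Apply $P_i$ to Cauchy vectors and use (D) on every edge. This gives estimates
$$\sigma_i\le\hat\sigma_i\le2\sigma_i+\mu/r_i,$$
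where the additive term absorbs the solver error. Define
$$b_0=\deg_E,\qquad b_i=\tfrac14b_{i-1}+8\cdot33\cdot48\;\hat\sigma_i\quad(1\le i\le L).$$
These weights are fixed from now on. They satisfy $b_i(u)\ge4^{-L}$ for every $u$. By (2), $b_0\le2\mu/r_0$. Summing a geometric series using (6) and (7) gives
$$b_i\cdot\phi\lesssim\frac{\sqrt{\kappa_i}}{r_i}\|\phi\|\qquad(\phi\ge0).\tag{10}$$

### The construction

We construct nested partitions $\Pi_L=\{V\},\Pi_{L-1},\dots,\Pi_0$, where $\Pi_0$ consists of the singletons. They form the hierarchy $T$. Let $\partial\Pi_i$ be the set of edges between different parts of $\Pi_i$, and let $\Delta_i=\deg_{\partial\Pi_i}$. Put $K=66\nu\lambda$.

For $i=L-1,\dots,1$, we obtain $\Pi_i$ from $\Pi_{i+1}$ as follows. Maintain a set $U$ of unassigned vertices and a set $Z$ of cut edges, starting from $U=V$ and $Z=\partial\Pi_{i+1}$. Perform the following *step* for $s=0,\dots,s^*-1$, where $s^*=O(\lambda)$ is large enough.

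1. Set $\pi=(b_i+\deg_Z)|_U$. Call $C\in\mathcal S$ *heavy* if $\pi(C)>K\delta(C)$, and *light* otherwise.
2. Draw a fresh labeling $z$ for $P_i$ from Lemma 7. Partition $U$ into *cells*: two vertices share a cell if they lie in the same part of $\Pi_{i+1}$, have the same label, and lie in the same heavy sets.
3. Let $H$ be the set of edges inside cells. Let $F$ be the set of edges outside $Z$ that join two different cells, and put $\beta=\deg_F$.
4. In the graph $(U,H)$, join each $u$ to a new source with capacity $\beta(u)$ and to a new sink with capacity $\pi(u)/16$. Compute a 2-fair cut. Let $U'\subseteq U$ be its source side, and let $A=U\setminus U'$.
5. Make each nonempty intersection of a cell with $A$ a part of $\Pi_i$. Let $H^\times$ be the set of edges of $H$ between $U'$ and $A$. Let $J$ consist of $H^\times$ and the edges of $F$ that meet $A$. Replace $Z$ by $Z\cup J$ and $U$ by $U'$.

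If $U\neq\emptyset$ after the last step, the level *fails*. In that case the nonempty intersections of $U$ with the parts of $\Pi_{i+1}$ become parts of $\Pi_i$.

In either case, $\partial\Pi_i$ is the disjoint union of $\partial\Pi_{i+1}$ and the sets $J$ of this level. Subscripts $(i,s)$ refer to the objects of a particular step. There are $O(\lambda^2)$ steps in total, and each takes $\tilde O(m)$ time.

### Deterministic properties

For each step, define $o=\pi|_{U'}+\deg_J$. Then
$$\pi_{i,s+1}\le o_{i,s},\qquad \deg_{J_{i,s}}\le o_{i,s}.$$

**Lemma 8.** In every step and for every $\phi\ge0$,
$$o\cdot\phi\le33\big(\beta\cdot\phi+\mathrm{TV}(\phi)\big),\tag{11}$$
$$\deg_J|_A\cdot\phi\le\tfrac18\,\pi|_A\cdot\phi+2\,\mathrm{TV}_{H[A]}(\phi).\tag{12}$$

*Proof.* Take a flow that certifies fairness. If $\operatorname{out}(u)$ denotes its net outflow at $u$ along an edge set $H'\subseteq H$, then $|\operatorname{out}\cdot\,\phi|\le\mathrm{TV}_{H'}(\phi)$.

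At $u\in A$, the net outflow along $H[A]$ is at least
$$\tfrac12\beta(u)+\tfrac12\deg_{H^\times}(u)-\tfrac1{16}\pi(u)=\tfrac12\deg_J(u)-\tfrac1{16}\pi(u).$$
This gives (12).

At $u\in U'$, the net outflow along $H[U']$ is at most $\beta(u)-\frac1{32}\pi(u)-\frac12\deg_{H^\times}(u)$. Hence
$$(\pi+16\deg_{H^\times})|_{U'}\cdot\phi\le32\big(\beta\cdot\phi+\mathrm{TV}(\phi)\big).$$
Every edge of $H^\times$ has an endpoint in $U'$, so
$$\deg_J\cdot\phi\le\beta\cdot\phi+2\deg_{H^\times}|_{U'}\cdot\phi+\mathrm{TV}(\phi).$$
Together these give (11). ∎

Put $\pi_i^*=\sum_s\pi_{i,s}|_{A_{i,s}}$ and $a_i=\sum_s\deg_{J_{i,s}}|_{A_{i,s}}$. We have $\pi_i^*+a_i\le b_i+\Delta_i$, with equality if level $i$ does not fail. The sets $A_{i,s}$ of one level are disjoint, so (12) sums to
$$a_i\cdot\phi\le\tfrac18\pi_i^*\cdot\phi+2\,\mathrm{TV}_{E\setminus\partial\Pi_i}(\phi).\tag{13}$$
Every edge of $J_{i,s}$ meets $A_{i,s}$. Therefore
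$$(\Delta_i-\Delta_{i+1})\cdot\phi\le2a_i\cdot\phi+\mathrm{TV}_{\partial\Pi_i}(\phi)\le\tfrac14(b_i+\Delta_i)\cdot\phi+4\,\mathrm{TV}(\phi).$$
Rearranging, in every execution and for all $\phi\ge0$,
$$\Delta_i\cdot\phi\le\tfrac43\Delta_{i+1}\cdot\phi+b_i\cdot\phi+6\,\mathrm{TV}(\phi)\qquad(0\le i<L).\tag{14}$$
The case $i=0$ holds because $\Delta_0=b_0$. Taking $\phi=1$ and using (10) and $\Delta_L=0$, we obtain
$$(b_i+\Delta_i)(V)\lesssim\sqrt\lambda/r_i.\tag{15}$$

### The cost of a cut

For each step define the seminorm
$$D(g)=\sum_{\text{cells }\Omega}\ \sum_{\{u,v\}\subseteq\Omega}\frac{\pi(u)\pi(v)}{\pi(\Omega)}|g(u)-g(v)|.$$
The vertices of a cell share a label, so the triangle inequality gives
$$D(g)\le\sum_u\pi(u)|g(u)-g(z(u))|.\tag{16}$$
A heavy set splits no cell, while a light set has $D(1_C)\le\pi(C)$. Thus
$$D(1_C)\le K\delta(C)\qquad(C\in\mathcal S).\tag{17}$$

**Lemma 9.** If no level fails, then for every $S\subseteq V$,
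$$\operatorname{cut}_T(S)\lesssim\lambda\delta(S)+\sum_{i,s}D_{i,s}(1_S).$$

*Proof.* We may assume $S\ne\emptyset,V$, so $\delta(S)\ge1$. Label the leaves by $1_S$ and the root by $0$. Label a part created in a step by the $\pi$-majority value of $1_S$ on its cell. Let $\varepsilon_i(u)\in\{0,1\}$ indicate that $1_S(u)$ differs from the label of the part of $\Pi_i$ containing $u$. Put $\mathrm{err}_i=(b_i+\Delta_i)\cdot\varepsilon_i$.

We have $\mathrm{err}_0=0$, and $\mathrm{err}_L\lesssim\delta(S)$ by (15). Labels are constant on parts, so
$$\mathrm{TV}_{E\setminus\partial\Pi_i}(\varepsilon_i)\le\delta(S),\qquad\mathrm{TV}(\varepsilon_i)\le\delta(S)+\mathrm{err}_i.$$

The minority weight of a cell is at most twice its contribution to $D(1_S)$. Hence $\pi_i^*\cdot\varepsilon_i\le2\sum_sD_{i,s}(1_S)$. By (13),
$$\mathrm{err}_i=(\pi_i^*+a_i)\cdot\varepsilon_i\le\tfrac94\sum_sD_{i,s}(1_S)+2\delta(S)\qquad(1\le i<L).$$

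The tree edges between levels $i$ and $i+1$ cost at most $\Delta_i\cdot(\varepsilon_i+\varepsilon_{i+1})$. By (14) and $b_i\le4b_{i+1}$, this is at most $\mathrm{err}_i+10\,\mathrm{err}_{i+1}+6\delta(S)$. Sum over $i$. ∎

## 6. Edge loads

Let $\mathbb E_{i,s}$ denote expectation conditioned on everything before the labeling of step $(i,s)$ is drawn. The weight $\pi_{i,s}$ is already determined at that point. Define the random seminorm
$$\bar D(g)=\sum_{i,s}\mathbb E_{i,s}D_{i,s}(g).$$
It vanishes on constants.

**Proposition 10.** There is $B=\lambda^{O(1)}$, independent of $p$, for which the following holds. With high probability no level fails. In $\tilde O(m)$ additional time one can compute $\rho\in\mathbb R^E_{\ge0}$ such that:

(a) $\bar D(g)\le\sum_ec_e\rho_e|\nabla_eg|$ for all $g\in\mathbb R^V$, and $\bar D(1_C)\le B\delta(C)$ for all $C\in\mathcal S$;

(b) $\mathbb E\sum_ep_e\rho_e\lesssim\lambda$;

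(c) $\mathbb E\sum_ep_e(\rho_e-B)_+\le1/\alpha$.

*Proof.* Let
$$\rho^\circ_e=1+48\sum_{i,s}\sum_u\pi_{i,s}(u)\psi_i(u,e).$$
With $v_j=\sum_{i\ge j}\sum_s\pi_{i,s}$, this equals
$$1+48\frac{c_e}{p_e}\sum_{j\ge1}t_j\sum_uv_j(u)|\nabla_eh_{j,u}|.$$
For any vector $\xi$ we have $\sum_uv_j(u)\xi_u\nabla_eh_{j,u}=\nabla_eP_j(v_j\xi/\mu)$, with entrywise products and quotients. So (C) and (D) give estimates $\rho^\circ\le\rho\le2\rho^\circ$ in $\tilde O(m)$ time.

**Part (a).** Combine (16), Lemma 7 and (5). Connectivity and $c_e\ge1$ give $|g(u)-g(y)|\le\mathrm{TV}(g)$. So the terms involving $\zeta$ total at most $\zeta n\sum_{i,s}\pi_{i,s}(V)\,\mathrm{TV}(g)$. By (15) we can fix $\zeta$ so that this is at most $\mathrm{TV}(g)$, which the summand $1$ in $\rho^\circ$ covers. The second assertion follows from (17), provided $B\ge KLs^*$.

**Failure probability.** An edge of $F$ either has differently labeled endpoints or leaves a heavy set. By Lemma 7, edges of the first kind contribute at most $48\sigma_i|_U$ to $\mathbb E_{i,s}\beta$. Edges of the second kind contribute total weight at most
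$$2\sum_{C\text{ heavy}}\delta(C)\le2\nu\,\pi(V)/K.$$
By (11) and the choices of $b_i$ and $K$, every fixed $\phi\ge0$ satisfies
$$\mathbb E_{i,s}[o_{i,s}\cdot\phi]\le\tfrac18\,b_i|_{U_{i,s}}\cdot\phi+\frac{\pi_{i,s}(V)}\lambda\|\phi\|_\infty+33\,\mathrm{TV}(\phi).\tag{18}$$
For $\phi=1$ the right side is at most $\pi_{i,s}(V)/4$. Together with $\pi_{i,s+1}\le o_{i,s}$ and (15), this gives
$$\mathbb E\,\pi_{i,s}(V)\lesssim4^{-s}\sqrt\lambda/r_i.\tag{19}$$
The same bound, with $s=s^*$, holds for the weight left after the last step. If the level fails, that weight is at least $4^{-L}$. Markov's inequality with a suitable $s^*=O(\lambda)$ makes the failure probability an arbitrarily small inverse polynomial.

**Part (b).** Write $\bar o_{i,s}=\mathbb E\,o_{i,s}$ and take expectations in (18). Bound the middle term by (19). Bound the first term by (10) when $s=0$, and by $b_i|_{U_{i,s}}\le o_{i,s-1}$ when $s\ge1$. For $s\ge1$ we get
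$$\bar o_{i,s}\cdot\phi\le\tfrac18\,\bar o_{i,s-1}\cdot\phi+O(4^{-s}/r_i)\|\phi\|_*+33\,\mathrm{TV}(\phi).$$
Solving this recurrence gives, for all $s\ge0$,
$$\bar o_{i,s}\cdot\phi\lesssim4^{-s}\frac{\sqrt{\kappa_i}}{r_i}\|\phi\|_*+\mathrm{TV}(\phi).$$

For $j\ge i$, (6) implies $\sqrt{\kappa_j}/r_j\le2^{-(j-i)/2}\sqrt{\kappa_i}/r_i$. Lemma 6(a) with $\gamma=4^{-s}2^{-(j-i)/2}$ therefore gives
$$\bar o_{j,s}\cdot\ell_i^E\lesssim2^{-s}2^{-(j-i)/4}\kappa_i.$$
With $\gamma=1$ and (10), it also gives $b_i\cdot\ell_i^E\lesssim\kappa_i$.

We have $\pi_{i,0}=b_i+\Delta_{i+1}\le b_i+\sum_{j>i}\sum_so_{j,s}$, and $\pi_{i,s}\le o_{i,s-1}$ for $s\ge1$. Thus $\sum_s\pi_{i,s}\le b_i+\sum_{j\ge i}\sum_so_{j,s}$. It follows that
$$\mathbb E\sum_ep_e\rho_e^\circ=1+48\sum_i\mathbb E\sum_s\pi_{i,s}\cdot\ell_i^E\lesssim1+\sum_i\kappa_i\lesssim\lambda.$$

**Part (c).** Let $Y=\{e:\rho_e>B\}$. By (b), $\mathbb E\sqrt{p(Y)}\lesssim\sqrt{\lambda/B}$.

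Fix a level $i$ and take $\bar\ell\ge\ell_i^Y$ from Lemma 6(b). This function is random, but (10), (14) and (15) hold in every execution and for all test functions. Iterate (14) $k$ times, stopping early if level $L$ is reached. With $\Delta_j=0$ for $j\ge L$,
$$
\begin{aligned}
\pi_{i,s}\cdot\ell_i^Y\le(b_i+\Delta_i)\cdot\bar\ell
&\lesssim(4/3)^k\Big(\frac{\sqrt\lambda}{r_i}\|\bar\ell\|+\mathrm{TV}(\bar\ell)+\Delta_{i+k}(V)\|\bar\ell\|_\infty\Big)\\
&\lesssim(4/3)^k\lambda^{3/2}\sqrt{p(Y)}+(2/3)^k\lambda.
\end{aligned}
$$
For $B\ge2$ we have $(\rho_e-B)_+\le2(\rho_e^\circ-1)\,1[e\in Y]$. Summing over the $O(\lambda^2)$ steps gives
$$\mathbb E\sum_ep_e(\rho_e-B)_+\lesssim(4/3)^k\frac{\lambda^4}{\sqrt B}+(2/3)^k\lambda^3.$$
Choose $k=O(\log(\alpha\lambda))$ so that the second term contributes at most $1/(2\alpha)$. Then $(4/3)^k=\lambda^{O(1)}$, and a sufficiently large $B=\lambda^{O(1)}$ does the same for the first term. ∎

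## 7. Proof of Theorem 2

### Truncating the loads

Given $\rho$, define for $C\in\mathcal S$
$$\eta_C=\frac1{\delta(C)}\sum_{e\in\partial C}c_e(\rho_e-B)_+.$$
Define *gains* on the disjoint union $E\sqcup\mathcal S$ by
$$\Gamma(e)=\min(\rho_e,B),\qquad\Gamma(C)=\alpha\min(\eta_C,B).$$
They lie in $[0,\alpha B]$, however large the loads are.

**Lemma 11.** Let $\theta$ represent $S$ as in Lemma 4. Then
$$\bar D(1_S)\le\sum_{e\in\partial S}c_e\Gamma(e)+\frac2\alpha\sum_{C\in\mathcal S}|\theta_C|\delta(C)\Gamma(C).$$

*Proof.* Write $1_S=\text{const}+g'+g''$. Here $g'$ collects the terms $\theta_C1_C$ with $\eta_C\le B$, and $g''$ collects the rest. Let $\Sigma=\sum_{\eta_C>B}|\theta_C|\delta(C)$.

By Proposition 10(a), $\bar D(g'')\le B\Sigma$, and
$$\bar D(g')\le\sum_ec_e\Gamma(e)|\nabla_eg'|+\sum_ec_e(\rho_e-B)_+|\nabla_eg'|.$$
Since $|\nabla_eg'|\le|\nabla_e1_S|+|\nabla_eg''|$, the first sum is at most $\sum_{e\in\partial S}c_e\Gamma(e)+B\Sigma$. Expanding $g'$, the second sum is at most $\sum_{\eta_C\le B}|\theta_C|\delta(C)\eta_C$. Adding these bounds proves the lemma. ∎

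### Multiplicative weights

Run
$$N=\big\lceil\alpha B+(\alpha\nu K)^2\lambda^3\big\rceil=\lambda^{O(1)}$$
rounds. In round $k$, let $q$ be the probability vector on $E\sqcup\mathcal S$ proportional to $\exp\big(\sum_{k'<k}\Gamma_{k'}/(\alpha B)\big)$. Set
$$p_e=\frac12\Big(\frac{c_e}{c(E)}+q_e+\sum_{C\in\mathcal S:\,e\in\partial C}q_C\frac{c_e}{\delta(C)}\Big).$$
This is a probability vector satisfying (2). Apply Sections 3–6 to it, obtaining a hierarchy $T_k$, a seminorm $\bar D_k$, loads $\rho$ and gains $\Gamma_k$. The seminorm is used only in the analysis. Each edge leaves at most $2\nu$ sets of $\mathcal S$, so a round takes $\tilde O(m)$ time.

By the definition of $p$,
$$q\cdot\Gamma_k\le2\sum_ep_e\rho_e+2\alpha\sum_ep_e(\rho_e-B)_+.$$
By Proposition 10, the expectation of this quantity given the earlier rounds is $O(\lambda)$.

Let $\Phi_k=\sum_{x\in E\sqcup\mathcal S}\exp\big(\sum_{k'\le k}\Gamma_{k'}(x)/(\alpha B)\big)$. Since $e^t\le1+2t$ on $[0,1]$,
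$$\mathbb E[\Phi_k\mid\text{earlier rounds}]\le\Phi_{k-1}\Big(1+\frac{O(\lambda)}{\alpha B}\Big).$$
By Markov's inequality, $\ln\Phi_N\lesssim\lambda+N\lambda/(\alpha B)$ with high probability. As $N\ge\alpha B$, it follows that $\frac1N\sum_k\Gamma_k(x)\lesssim\lambda$ for every $x\in E\sqcup\mathcal S$. Lemmas 4 and 11 then give, simultaneously for all $S$,
$$\frac1N\sum_k\bar D_k(1_S)\lesssim\lambda\delta(S).\tag{20}$$

### From conditional expectations to all cuts

For each step of each round, let $Q(g)$ be defined like $D(g)$, but with $|g(u)-g(v)|^2$ in place of $|g(u)-g(v)|$. Then $Q(1_S)=D(1_S)$. By the variance identity,
$$Q(g)=\sum_{\text{cells }\Omega}\ \min_{t\in\mathbb R}\sum_{u\in\Omega}\pi(u)(g(u)-t)^2.$$
Let $\mathbf Q$ be the positive semidefinite matrix, indexed by $\mathcal S$, with
$$y^\top\mathbf Qy=Q\Big(\sum_{C\in\mathcal S}\frac{y_C}{\sqrt{\delta(C)}}1_C\Big).$$
Indicators of heavy sets are constant on cells, and each vertex lies in at most $\nu$ sets. Therefore
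$$y^\top\mathbf Qy\le\sum_u\pi(u)\Big(\sum_{\text{light }C\ni u}\frac{y_C}{\sqrt{\delta(C)}}\Big)^2\le\nu\sum_{\text{light }C}y_C^2\frac{\pi(C)}{\delta(C)}\le\nu K\sum_Cy_C^2.$$

The matrices $\mathbf Q-\mathbb E[\mathbf Q\mid\text{past}]$, over all $O(N\lambda^2)$ steps, are thus martingale differences of norm at most $\nu K$. By (E), with high probability,
$$\sum_{\text{steps}}\big(\mathbf Q-\mathbb E[\mathbf Q\mid\text{past}]\big)\preceq O\big(\nu K\sqrt{N\lambda^3}\big)I\preceq O(N/\alpha)\,I.$$

For any $S$, take $\theta$ from Lemma 4 and set $y_C=\theta_C\sqrt{\delta(C)}$. Then $y^\top\mathbf Qy=D(1_S)$. Also $\sum_Cy_C^2\le\alpha\delta(S)$, because $\theta_C^2=|\theta_C|$. So, simultaneously for all $S$,
$$\frac1N\sum_{\text{steps}}D(1_S)\le\frac1N\sum_k\bar D_k(1_S)+O(\delta(S)).\tag{21}$$

With high probability no level of any round fails. Lemma 9, (20) and (21) now give
$$\frac1N\sum_k\operatorname{cut}_{T_k}(S)\lesssim\lambda\,\delta(S)\qquad\text{for all }S\subseteq V.$$
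This proves Theorem 2. ∎

## 8. Proof of Theorem 1

Now allow arbitrary capacities in $[1,W]$. For each power of two $\tau\in[1,mW]$, apply Theorem 2 to the integer capacities
$$c_e^\tau=\min\{\lceil mc_e/\tau\rceil,\ mn\},$$
with cut function $\delta^\tau$. We need only those $\tau$ for which some edge has $c_e\in[\tau/m,2\tau)$. There are polynomially many such values, so all runs succeed together with high probability.

Let $\mathcal C$ consist of all nodes of all the resulting hierarchies. There are $O(\log(mW))$ runs, so the time and size bounds follow.

Fix $S\ne\emptyset,V$, and choose $\tau$ with $\tau\le\delta(S)<2\tau$. The largest edge of $\partial S$ shows that this $\tau$ was used. We have $\delta^\tau(S)\le3m$. So some hierarchy gives a representation (1) with
$$\sum_C|\theta_C|\delta^\tau(C)\le O(\lambda)\,m<mn.$$
Hence no set with $\theta_C\neq0$ has a boundary edge with $c^\tau_e=mn$. Each such set therefore satisfies $\delta(C)\le(\tau/m)\delta^\tau(C)$, and
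$$\sum_C|\theta_C|\delta(C)\lesssim\lambda\tau\le\lambda\delta(S).\tag{22}$$

Suppose a demand $\chi$ satisfies $|\chi(C)|\le\delta(C)$ for all $C\in\mathcal C$. By (1) and (22),
$$|\chi(S)|=\Big|\sum_C\theta_C\chi(C)\Big|\lesssim\lambda\delta(S)\qquad\text{for every }S.$$
By max-flow/min-cut, $\chi$ can be routed with congestion $O(\log n)$. ∎

**Corollary 12.** Sparsest cut with $k$ arbitrary weighted demand pairs has a randomized $O(\log n)$-approximation running in time $(m+k)\log^{O(1)}n\cdot\log(2W)$.

*Proof.* Let $\operatorname{dem}(S)$ be the demand separated by $S$. By (1), $\operatorname{dem}(S)\le\sum_C|\theta_C|\operatorname{dem}(C)$. Applying (22) to an optimal $S$ shows that some $C\in\mathcal C$ has $\delta(C)/\operatorname{dem}(C)$ within $O(\log n)$ of the optimum. All these ratios can be computed by walking along the tree paths of the edges and demand pairs. ∎

## 9. Proof of Theorem 3

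**Part (a).** Let $\mathcal C$ have total size at most $\Lambda k^2$, and discard $\emptyset$ and $V$ from it. Put $q=\lceil8\Lambda\rceil$. Call the powers of $q$ in $[1,k/4]$ *scales*. Their number is $J=\Omega(\log n/\log(2\Lambda))$.

Choose $y$ uniformly from $\{k/4+1,\dots,3k/4\}$, and let $S$ consist of rows $1,\dots,y$. For a scale $w$ and a column, consider the demand $+1/w$ on rows $y-w+1,\dots,y$ and $-1/w$ on rows $y+1,\dots,y+w$. It can be routed with congestion $1$ along the vertical edges between these rows. Call these edges, over all columns, the *$w$-strip*. A fixed edge lies in the $w$-strip with probability at most $4w/k$.

Call $w$ *small for $C$* if $w<|C|/(q\delta(C))$. Delete a column if, for some $C\in\mathcal C$ and some $w$ small for $C$, it contains an edge of $\partial C$ in the $w$-strip. The strips are nested, so the expected number of deleted columns is at most
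$$\sum_C\delta(C)\frac{4|C|}{q\,\delta(C)\,k}\le\frac k2.$$
Fix a value of $y$ with at most $k/2$ deletions. Let $\chi_w$ be the sum of the scale-$w$ demands over the surviving columns, and let $\chi=\sum_w\chi_w$.

For $C\in\mathcal C$, there are three kinds of scales.

- If $w$ is small for $C$, the routing of $\chi_w$ avoids $\partial C$, so $\chi_w(C)=0$.
- The scales $w\ge|C|/\delta(C)$ contribute at most $\sum_w|C|/w\le2\delta(C)$ in absolute value.
- At most one scale remains. It contributes at most $\delta(C)$, because $\chi_w$ is routable with congestion $1$.

Thus $\chi/3$ satisfies all constraints of $\mathcal C$. But $\chi(S)\ge Jk/2$ and $\delta(S)=k$. So the quality of $\mathcal C$ is at least $J/6$.

**Part (b).** Fix a hierarchy $T$, and fix optimal labelings for the $2(k-1)$ axis-parallel cuts. Give each tree edge a length equal to the number of these labelings that cut it. The resulting tree distance $d$ dominates grid distance. Moreover, the sum of $\operatorname{cut}_T$ over these cuts equals $\sum_{uv\in E}d(u,v)$.

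We claim that every $2r\times2r$ subgrid has at least $r$ edges with $d\ge r$. Suppose not. Then at least $r+1$ of its rows and at least $r+1$ of its columns contain no such edge; call them *clean*.

For a clean row and a clean column, the tree paths of their edges form a subtree. Any two of these subtrees intersect, so all of them share a node $x$. Hence the vertices at distance less than $r/2$ from $x$ meet the union of every clean row with every clean column. They therefore meet all clean rows or all clean columns. Two of them then have grid distance at least $r$ and tree distance less than $r$, a contradiction.

Consequently,
$$\sum_{uv\in E}d(u,v)\ge\sum_{r=1}^{k/2}r\Big\lfloor\frac k{2r}\Big\rfloor^2=\Omega(k^2\log k).$$
The axis-parallel cuts have total capacity less than $2k^2$. Averaging over $T$ finishes the proof. ∎

## References

- [ADK] D. Agassy, D. Dorfman, H. Kaplan. Improved tree sparsifiers in near-linear time. ICALP 2026; arXiv:2511.06574.
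- [AKO] A. Andoni, R. Krauthgamer, K. Onak. Streaming algorithms via precision sampling. FOCS 2011.
- [AKPW] N. Alon, R. Karp, D. Peleg, D. West. A graph-theoretic game and its application to the $k$-server problem. SIAM J. Comput., 1995.
- [BDKY] I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin. Disorder, entropy and harmonic functions. Ann. Probab., 2015.
- [FLL] H. Fleischmann, G. Z. Li, J. Li. Faster weak expander decompositions and approximate max flow. ICALP 2026; arXiv:2511.02943.
- [GHRSS] G. Goranci, M. Henzinger, H. Räcke, S. Sachdeva, A. R. Sricharan. Electrical flows for polylogarithmic competitive oblivious routing. ITCS 2024.
- [GNS] O. Gurel-Gurevich, A. Nachmias, S. Sachdeva. A tight bound on localization of electrical flows. Preprint, 2026. Cited from memory, for credit only.
- [HMR] M. Henzinger, R. Münk, H. Räcke. An improved quality hierarchical congestion approximator in near-linear time. arXiv:2511.03716.
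- [I] P. Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. J. ACM, 2006.
- [KT] J. Kleinberg, É. Tardos. Approximation algorithms for classification problems with pairwise relationships. J. ACM, 2002.
- [LNPS] J. Li, D. Nanongkai, D. Panigrahi, T. Saranurak. Near-linear time approximations for cut problems via fair cuts. SODA 2023; arXiv:2203.00751.
- [LRW] J. Li, S. Rao, D. Wang. Congestion-approximators from the bottom up. SODA 2025; arXiv:2407.04976.
- [P] R. Peng. Approximate undirected maximum flows in $O(m\,\mathrm{polylog}(n))$ time. SODA 2016.
- [R] H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
- [RS] H. Räcke, C. Shah. Improved guarantees for tree cut sparsifiers. ESA 2014.
- [RST] H. Räcke, C. Shah, H. Täubig. Computing cut-based hierarchical decompositions in almost linear time. SODA 2014.
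- [SRS] A. Schild, S. Rao, N. Srivastava. Localization of electrical flows. SODA 2018.
- [ST] D. Spielman, S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. SIAM J. Matrix Anal. Appl., 2014.
- [SW] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
- [T] J. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math., 2012.
- [V] T. Vaughn. Cut-matching with attenuation: faster expander decompositions and approximate max flow. arXiv:2611.36753.
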